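\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,hyperref}

\DeclareMathOperator{\inr}{int}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\def\e{\epsilon}
\def\a{\alpha}
\def\b{\beta}
\def\R{\mathbf{R}}
\def\RP{\mathbf{RP}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{\bf Definition}

\begin{document}

\title{A spectral condition for uniqueness in the Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition under which a curve in $\R^3$ bounds only one minimal surface, with no restriction on genus, orientability or stability. Let $\Omega(\Gamma)\subset S^2$ be the set of directions in which the height function on a smooth simple closed curve $\Gamma$ has more than one maximum. Our main result is that if the first Dirichlet eigenvalue of $\Omega(\Gamma)$ is greater than $2$, then $\Gamma$ bounds exactly one immersed minimal surface, and this surface is an embedded disk. The condition holds as soon as one fifth of all directions give a single maximum. For the proof, we show that the width by which parallel planes can separate two crossing paths on minimal surfaces is a subsolution of $\Delta+2$ on the sphere.

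As an application, every simple closed curve of total curvature at most $3.6\pi$ bounds exactly one minimal surface. This was known up to about $3\pi$, and it fails for some curves of total curvature less than $4\pi$.
\end{abstract}

\maketitle

\section{Introduction}

The Plateau problem asks for a minimal surface with a prescribed boundary curve. In the early 1930s, Douglas \cite{Do} and Rad\'o \cite{Ra} solved it in the class of disks. In 1979, building on the work of Federer and Fleming \cite{FeF}, Hardt and Simon \cite{HSi} showed that every smooth simple closed curve in $\R^3$ also bounds an embedded absolutely area minimizing surface. The two solutions need not agree, and there may be many others. Bourni and Coskunuzer \cite{BC} showed that in the boundary of a strictly mean convex $3$-manifold, a $C^0$ generic nullhomologous curve bounds several stable minimal surfaces, and that its area minimizers have large genus. They also found curves which bound nonembedded stable surfaces, and asked for a condition on the curve that forces all of its minimal surfaces to be embedded.

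Two kinds of conditions are classical. The first is that the curve projects onto a convex plane curve. Then it bounds only one minimal disk by Rad\'o \cite{Ra}, and no minimal surface of any other type by Meeks \cite{Me}.

The second is a bound on the total curvature. Nitsche \cite{Ni} proved that an analytic curve of total curvature at most $4\pi$ bounds only one minimal disk. Meeks and Yau \cite{MY} excluded other topological types for extreme curves of total curvature less than $4\pi$. For arbitrary curves, Ekholm, White and Wienholtz \cite{EWW} proved that below $4\pi$ all minimal surfaces are embedded, but they also found minimal M\"obius strips in this range. It is conjectured that no orientable surface of positive genus occurs there (see \cite{EWW, MP}). The best result so far is due to White \cite{Wh}, who used mean curvature flow to show that a minimal surface must be a disk if its boundary has total curvature at most $3\pi$. For orientable surfaces his bound is $(2\pi)^{3/2}e^{-1/2}\approx3.04\pi$.

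In this paper, we give a condition which involves neither a projection nor the curvature. We call a unit vector $n$ a {\em one-bridge direction} of $\Gamma$ if the height function $x\cdot n$ rises once and falls once along $\Gamma$. Let $\Omega(\Gamma)\subset S^2$ be the set of all other directions. Our main result is the following (Theorem \ref{unique}).

\smallskip
{\em If $\Gamma$ is smooth and the first Dirichlet eigenvalue of $\Omega(\Gamma)$ is greater than $2$, then $\Gamma$ bounds exactly one immersed minimal surface, and this surface is an embedded disk.}
\smallskip

\noindent This gives an answer in $\R^3$ to the question of Bourni and Coskunuzer. It also contains the theorem of Rad\'o and Meeks for smooth, strictly convex parallel projections (Remark \ref{rado}).

In Section \ref{applications}, we show that the eigenvalue condition holds whenever at least one fifth of all directions are one-bridge directions (Corollary \ref{fifth}). Such curves can have arbitrarily large total curvature. We then deduce that every simple closed curve of total curvature at most $3.6\pi$, smooth or not, bounds exactly one minimal surface (Theorem \ref{tc}). We do not settle the conjecture for orientable surfaces, which remains open between this bound and $4\pi$.

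The proof rests on a function on the sphere which compares two minimal surfaces with the same boundary. Take a path on each surface, so that the four endpoints alternate along $\Gamma$. Let $w(n)$ be the largest width of a slab, normal to $n$, which has the first path below it and the second above it. We prove that the positive part of $w$ satisfies $\Delta w+2w\ge0$ (Theorem \ref{subsolution}). Since it vanishes in the one-bridge directions, the eigenvalue condition forces it to vanish everywhere. If one of the two surfaces is a disk, this implies that it is contained in the other (Theorem \ref{contain}).

Several ingredients come from earlier work. Following the level sets of a height function out to the boundary is Rad\'o's idea \cite{Ra}. That the support function of a minimal surface solves $\Delta g+2g=0$ is classical, and the use of the eigenvalue $2$ together with a Faber--Krahn inequality goes back to Barbosa and do Carmo \cite{BdC}. Recently, Tkachev \cite{Tk} has treated the support functions of the convex hulls of the sections of a minimal tube as viscosity subsolutions, for a different equation. What is new here is the use of mountain pass values, which gives a subsolution regardless of the topology of the surfaces.

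\section{Preliminaries}

In this section we fix the terminology and state the known results that we will use.

\begin{defn}
Let $\Gamma$ be a simple closed curve in $\R^3$. A {\em minimal surface bounded by $\Gamma$} is a continuous map $X:\Sigma\to\R^3$, defined on a compact connected Riemannian surface, which is conformal and harmonic in the interior and maps $\partial\Sigma$ homeomorphically onto $\Gamma$. Branch points are allowed, and $\Sigma$ need not be orientable.

We call $X$ a {\em minimal disk} if $\Sigma$ is a disk, and {\em embedded} if it is injective. We call it {\em regular at the boundary} if it is smooth up to $\partial\Sigma$ and is an immersion there. Two minimal surfaces are the same if they differ by a homeomorphism of their domains.
\end{defn}

\begin{defn}
Two pairs $\{a,a'\}$ and $\{b,b'\}$ of points of $\Gamma$ {\em alternate} if the four points are distinct and occur in the cyclic order $a,b,a',b'$. We let $\Omega(\Gamma)$ be the set of $n\in S^2$ for which there are alternating pairs with
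\[\max\{a\cdot n,\ a'\cdot n\}<\min\{b\cdot n,\ b'\cdot n\}.\]
This set is open and invariant under $n\mapsto-n$. The points of its complement are the {\em one-bridge directions}.
\end{defn}

\begin{defn}
For an open set $O\subset S^2$, we let $\lambda_1(O)$ be the infimum of $\int|\nabla f|^2/\int f^2$ over the nonzero Lipschitz functions with compact support in $O$, with $\lambda_1(\emptyset)=\infty$.

A {\em solution} is a smooth function $g$ with $\Delta g+2g=0$. A Lipschitz function $f$ on $O$ is a {\em subsolution} if
\[\int\nabla f\cdot\nabla\psi\le2\int f\psi\]
for every Lipschitz $\psi\ge0$ with compact support in $O$. It is a {\em supersolution} if $-f$ is a subsolution.
\end{defn}

\begin{thm}\cite{Do,Ra}\label{douglas}
Every rectifiable simple closed curve in $\R^3$ bounds a minimal disk.
\end{thm}

\begin{thm}\cite{HSi}\label{hs}
Every smooth simple closed curve in $\R^3$ is the boundary of a compact connected minimal surface which is smoothly embedded up to the boundary.
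\end{thm}

\begin{thm}\cite{EWW}\label{eww}
If a simple closed curve has total curvature less than $4\pi$, then every minimal surface bounded by it is embedded, up to and including the boundary.
\end{thm}

\begin{thm}\cite{Mi}\label{milnor}
The total curvature of a closed curve $\Gamma$ is $\frac12\int_{S^2}\mu(n)\,dn$, where $\mu(n)$ is the number of local maxima of $x\cdot n$ on $\Gamma$.
\end{thm}

We also need the standard local description of a minimal surface. In a conformal coordinate $z$ centered at an interior point $p$, we have
\begin{equation}\label{expansion}
X=X(p)+\re(c\,z^m)+O(|z|^{m+1}),
\end{equation}
where $m\ge1$ and $c\in\mathbf{C}^3$ is a nonzero isotropic vector. The {\em normals} at $p$ are the two unit vectors $n$ with $c\cdot n=0$. The point $p$ is a branch point if $m>1$.

We call $p$ a {\em saddle point} if $m=1$ and the Gauss curvature at $p$ is not zero. Unless $X$ lies in a plane, the interior points which are not saddle points are isolated. Let $n_0$ be a normal at a saddle point $p$. For $n$ near $n_0$, the function $X\cdot n$ has a nondegenerate critical point $p(n)$ near $p$. The support function $g(n)=X(p(n))\cdot n$ satisfies
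\begin{equation}\label{support}
\nabla g+g\,n=X(p(n)),\qquad \Delta g+2g=0,
\end{equation}
since $\Delta g+2g$ is, up to sign, the sum of the principal radii of curvature.

Finally, we recall how to recognize a subsolution.

\begin{lem}\label{barrier}
Let $f$ be Lipschitz on $O$. Suppose that for every $n_0\in O$ outside a finite set there is a smooth function $g$, defined near $n_0$, with
\[\Delta g+2g\ge0,\qquad g\le f,\qquad g(n_0)=f(n_0).\]
Then $f$ is a subsolution.
\end{lem}

\begin{proof}
Let $B$ be a small closed disk in $O$ which misses the finite set, and let $e$ be a linear function which is positive on $B$. Division by $e$ turns $\Delta+2$ into an elliptic operator without zeroth order term. Let $u$ be a solution on $B$ with $u\ge f$ on $\partial B$. If $(f-u)/e$ attains its maximum at an interior point, then $(g-u)/e$ has a local maximum there. By the strong maximum principle, both functions are constant near that point. Hence the maximum is also attained on $\partial B$, and $f\le u$ in $B$.

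For continuous functions, this comparison property is equivalent to $\Delta f+2f\ge0$ in the sense of distributions. To remove the finite set, we multiply the test function by cutoff functions $\eta$ which vanish near that set and have $\int|\nabla\eta|\to0$.
\end{proof}

\noindent{\bf Convention:} We identify $\partial\Sigma$ with $\Gamma$ by means of $X$. The area of a set $O\subset S^2$ is denoted by $|O|$.

\section{Separating paths on minimal surfaces by planes}

In this section, we construct the subsolution on which all our results depend. The curve $\Gamma$ is an arbitrary simple closed curve.

To avoid any assumption on the boundary behavior, we work with slightly smaller surfaces. Let $X:\Sigma\to\R^3$ be a minimal surface bounded by $\Gamma$. A neighborhood of $\partial\Sigma$ is conformally a round annulus. Removing thinner and thinner round collars, we get compact subsurfaces $\Sigma_j\subset\inr\Sigma$ and homeomorphisms $\phi_j:\Sigma\to\Sigma_j$ which converge uniformly to the identity. Each $\partial\Sigma_j$ is a real analytic circle, and we choose it free of branch points. We call the maps $X_j=X\circ\phi_j$ the {\em truncations} of $X$. They converge uniformly to $X$.

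\subsection{A mountain pass lemma}\

Fix distinct points $b,b'\in\Gamma$, and let $I$ and $J$ be the components of $\Gamma\setminus\{b,b'\}$. For a continuous map $Z:\Sigma\to\R^3$, we define
\[\ell_Z(n)=\inf_\a\ \max_\a\ Z\cdot n,\]
where $\a$ runs over the paths in $\Sigma$ from $I$ to $J$. This is a Lipschitz function on $S^2$ with constant at most $\max|Z|$, and $|\ell_Z-\ell_{Z'}|\le\max|Z-Z'|$.

A path from $I$ to $J$ might have to cross several passes at the same height. The mountain pass value would then be a maximum of several solutions, and it would not be a supersolution. The point of the next lemma is that one pass always suffices, because every valley of a minimal surface reaches the boundary.

\begin{lem}\label{pass}{\bf (Mountain pass lemma)}
For each truncation $X_j$, there is a finite set $F=-F\subset S^2$ such that the following holds for any choice of $b,b'$. Suppose that $n_0\notin F$ and
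\[t:=\ell_{X_j}(n_0)<\min\{X_j(b)\cdot n_0,\ X_j(b')\cdot n_0\}.\]
Then there is a solution $g$ near $n_0$, and for each $n$ near $n_0$ a path $\a_n$ from $I$ to $J$, such that
\begin{itemize}
\item[(i)] $g(n_0)=t$ and $\nabla g(n_0)+t\,n_0\in X(\Sigma)$;
\item[(ii)] $X_j\cdot n\le g(n)$ on $\a_n$, and in particular $\ell_{X_j}\le g$;
\item[(iii)] the endpoints of $\a_n$ converge to those of $\a_{n_0}$ as $n\to n_0$.
\end{itemize}
\end{lem}

\begin{proof}
Using $\phi_j$, we work with $X$ on $\Sigma_j$ and regard $I,J$ as arcs of $\partial\Sigma_j$. Let $F$ be the set of normals at the points of $\Sigma_j$ which are not saddle points. It is finite, also when $X$ lies in a plane. The function $h=X\cdot n_0$ is harmonic and nonconstant in $\inr\Sigma$.

\smallskip
{\em Step 1: finding the pass.} Let $K=\Sigma_j\cap\{h\le t\}$. It does not contain $b$ or $b'$. A Hausdorff limit of a minimizing sequence of paths is a connected subset of $K$ which meets both $I$ and $J$.

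We call the components of $\Sigma_j\cap\{h<t\}$ {\em basins}. By the minimum principle, every basin meets $\partial\Sigma_j$. Since $h$ is analytic and nonconstant on $\partial\Sigma_j$, there are finitely many basins. By the definition of $t$, no basin meets both $I$ and $J$. So each one is either an $I$-basin or a $J$-basin.

Let $K_I$ be the union of $K\cap I$ and the closures of the $I$-basins, and define $K_J$ in the same way. These sets are closed. They cover $K$, because a point of $K\cap\inr\Sigma_j$ is not a local minimum of $h$. Hence they have a common point $p$, and necessarily $h(p)=t$. After possibly exchanging $I$ and $J$, one of the following holds.
\begin{itemize}
\item[(a)] $p\in\inr\Sigma_j$, and $p$ is in the closure of an $I$-basin and of a $J$-basin.
\item[(b)] $p\in I$, and $p$ is in the closure of a $J$-basin.
\end{itemize}

\smallskip
{\em Step 2: moving the pass.} In a small neighborhood $V$ of $p$ in $\inr\Sigma$, the set $\{h<t\}$ consists of finitely many sectors with vertex $p$. We fix a conformal coordinate on $V$, and use it to speak of segments and bisectors.

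Suppose first that $n_0$ is not a normal at $p$. We put $p(n)=p$ and $g(n)=X(p)\cdot n$. By \eqref{expansion},
\[X\cdot n-g(n)=\re\big((c\cdot n)z^m\big)+O(|z|^{m+1})\]
uniformly in $n$, with $c\cdot n_0\ne0$. So for $n$ near $n_0$, we have $X\cdot n\le g(n)$ on a fixed short segment from $p$ along the bisector of each sector.

Suppose next that $n_0$ is a normal at $p$. Then $p$ is a saddle point, since $n_0\notin F$, and we take $p(n)$ and $g$ as in \eqref{support}. There are two sectors, and the second derivative of $h$ along their common bisector is negative. So for $n$ near $n_0$, we have $X\cdot n\le g(n)$ on a segment of fixed length which is centered at $p(n)$ and parallel to this bisector.

In both cases $g$ is a solution and satisfies (i).

\smallskip
{\em Step 3: the paths.} In case (a), one sector lies in an $I$-basin and another in a $J$-basin. We join the far ends of the corresponding segments to fixed points of $I$ and $J$ by paths in these basins. These paths can be taken in a fixed compact subset of $\{h<t\}$, so $X\cdot n<g(n)$ on them for $n$ near $n_0$. Together with the segments, they form $\a_n$.

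In case (b), we take $V$ so small that $V\cap\partial\Sigma_j\subset I$. Some sector $S$ meets the $J$-basin. It cannot meet $\partial\Sigma_j$, since otherwise that basin would reach $I$. Hence $S\subset\inr\Sigma_j$, so the bisector of $S$ is transverse to $\partial\Sigma_j$ and points inward. The segment of Step 2 therefore meets $\partial\Sigma_j$ at a single point, which lies in $I$ and tends to $p$ as $n\to n_0$. We let $\a_n$ start at that point, follow the segment into $S$, and continue through the basin to a fixed point of $J$.
\end{proof}

\subsection{The separation function}\

Let $X:\Sigma\to\R^3$ and $Y:\Sigma'\to\R^3$ be two minimal surfaces bounded by $\Gamma$, possibly equal.

\begin{defn}
A {\em crossing pair} consists of a path $\a$ in $\Sigma$ and a path $\b$ in $\Sigma'$, whose endpoints lie on $\Gamma$ and form alternating pairs. The {\em separation function} of $X$ and $Y$ is
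\[w(n)=\sup_{(\a,\b)}\Big(\min_\b\,Y\cdot n-\max_\a\,X\cdot n\Big),\]
where the supremum is over all crossing pairs. We put $w^+=\max\{w,0\}$.
\end{defn}

The function $w$ is Lipschitz. Looking at the endpoints of a crossing pair, we see that
\begin{equation}\label{supp}
\{w>0\}\subset\Omega(\Gamma).
\end{equation}

\begin{thm}\label{subsolution}
The function $w^+$ is a subsolution on $S^2$.
\end{thm}

\begin{proof}
Take truncations with $|X_j-X|\le\e_j$ and $|Y_j-Y|\le\e_j$, where $\e_j\to0$. Define $w_j$ by the same formula as $w$, using $X_j$ and $Y_j$. Then $|w_j-w|\le2\e_j$. It suffices to show that $\max\{w_j,2\e_j\}$ is a subsolution, since these functions converge uniformly to $w^+$.

We use Lemma \ref{barrier}. At a point where $w_j\le2\e_j$, the constant $2\e_j$ serves as the function $g$. So let $w_j(n_0)>2\e_j$, where $n_0$ is outside the finite sets which Lemma \ref{pass} assigns to $X_j$ and $Y_j$.

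Choose a maximizing sequence of crossing pairs $(\a^i,\b^i)$ with
\[\max_{\a^i}X_j\cdot n_0\to t,\qquad\min_{\b^i}Y_j\cdot n_0\to t',\qquad t'-t=w_j(n_0).\]
We may assume that the endpoints of $\a^i$ converge to $a,a'$, and those of $\b^i$ to $b,b'$. Since $|X_j-Y_j|\le2\e_j<t'-t$ on $\Gamma$, the function $X_j\cdot n_0$ is at most $t$ at $a,a'$ and greater than $t$ at $b,b'$. Hence the limit pairs still alternate. After adding short boundary arcs, we may assume that every $\a^i$ joins $a$ to $a'$ and every $\b^i$ joins $b$ to $b'$.

Consider $\ell_{X_j}$ for the points $b,b'$. The paths $\a^i$ show that $\ell_{X_j}(n_0)\le t$. Equality holds, because any path between the two components of $\Gamma\setminus\{b,b'\}$ forms a crossing pair with $\b^i$. Lemma \ref{pass} now gives a solution $g$ with $g(n_0)=t$, and paths $\a_n$ on which $X_j\cdot n\le g(n)$. Let $a_1,a_1'$ be the endpoints of $\a_{n_0}$. They alternate with $b,b'$, and $Y_j\cdot n_0\le t+2\e_j<t'$ at both of them.

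Next, consider $\ell_{Y_j}$ for the points $a_1,a_1'$. The paths $\b^i$ show that $\ell_{Y_j}(-n_0)\le-t'$. Again equality holds, because any path between the two components of $\Gamma\setminus\{a_1,a_1'\}$ forms a crossing pair with $\a_{n_0}$. Applying Lemma \ref{pass} to $Y_j$ at $-n_0$, we get a solution $g'$ near $n_0$ with $g'(n_0)=t'$, and paths $\b_n$ on which $Y_j\cdot n\ge g'(n)$.

The paths $\a_{n_0}$ and $\b_{n_0}$ form a crossing pair. By (iii) of Lemma \ref{pass}, so do $\a_n$ and $\b_n$ for $n$ near $n_0$. Therefore $w_j\ge g'-g$ near $n_0$, with equality at $n_0$, and Lemma \ref{barrier} applies.
\end{proof}

\begin{cor}\label{vanish}
If $\lambda_1(\Omega(\Gamma))>2$, then $w\le0$ for any two minimal surfaces bounded by $\Gamma$.
\end{cor}

\begin{proof}
For $\e>0$, the function $\psi=\max\{w-\e,0\}$ has compact support in $\Omega(\Gamma)$ by \eqref{supp}. Theorem \ref{subsolution} gives
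\[\lambda_1(\Omega(\Gamma))\int\psi^2\le\int|\nabla\psi|^2\le2\int w^+\psi.\]
Letting $\e\to0$, we get $w^+\equiv0$.
\end{proof}

\section{Results on Uniqueness and Embeddedness}

In this section, we prove the main theorem. The first step is to see what it means for the separation function to be nonpositive.

Here is the idea. A saddle point of a minimal disk is a mountain pass between two boundary arcs. If $w\le0$, then any other minimal surface with the same boundary must have its pass between these arcs at exactly the same height, and this remains true when we tilt the direction. By \eqref{support}, the height of a pass as a function of the direction determines its position. So the two passes are at the same point of $\R^3$.

\begin{thm}\label{contain}
Let $X:\Sigma\to\R^3$ be a minimal surface and $Y:D\to\R^3$ a minimal disk, both bounded by a simple closed curve $\Gamma$. If their separation function satisfies $w\le0$, then $Y(D)\subset X(\Sigma)$. In particular, this holds if $\lambda_1(\Omega(\Gamma))>2$.
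\end{thm}

\begin{proof}
Suppose that $\Gamma$ lies in a plane. Then so do $X$ and $Y$. The map $Y$ is holomorphic or antiholomorphic, so its image is the closed region bounded by $\Gamma$. The map $X$ covers this region, because its degree mod $2$ there is one.

Otherwise, the saddle points of $Y$ are dense in $D$. It then suffices to show that $Y(p)\in X(\Sigma)$ for each saddle point $p$. Let $n_0$ be a normal at $p$, and let $p(n)$ and $g(n)$ be as in \eqref{support}, for the map $Y$.

The set $\{Y\cdot n_0\ne g(n_0)\}$ has four sectors at $p$. By the maximum principle, each of them lies in a component of this set which reaches the boundary. As in the proof of Lemma \ref{pass}, we get points $a,a',b,b'\in\Gamma$ and a neighborhood $O$ of $n_0$ with the following property. For $n\in O$, there are paths $\a_n$ from $a$ to $a'$ and $\b_n$ from $b$ to $b'$ in $D$, both through $p(n)$, such that
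\[Y\cdot n<g(n)\ \text{ on }\a_n\setminus\{p(n)\},\qquad Y\cdot n>g(n)\ \text{ on }\b_n\setminus\{p(n)\}.\]
The two paths meet only at $p(n)$, where they cross. Since $D$ is a disk, $\{a,a'\}$ and $\{b,b'\}$ alternate. Let $I,J$ and $\ell_X$ be defined by the points $b,b'$.

\smallskip
{\em Step 1: $\ell_X=g$ on $O$.} Every path in $\Sigma$ from $I$ to $J$ forms a crossing pair with $\b_n$. Since $w(n)\le0$, we get $\ell_X(n)\ge g(n)$.

Suppose that the inequality is strict, and choose $s$ with
\[g(n)<s<\min\{\ell_X(n),\ b\cdot n,\ b'\cdot n\}.\]
Approximate $X\cdot n$ uniformly by a smooth function $h$ on $\Sigma$, such that $s$ is a regular value of both $h$ and $h|_{\partial\Sigma}$. Let $Q$ be the union of the components of $\{h\le s\}$ which meet $I$. If the approximation is close enough, $Q$ is disjoint from the closure of $J$.

The arcs of $\overline I\setminus Q$ and the curves of $Q\cap\{h=s\}$ then fit together into a compact $1$-manifold whose only endpoints are $b$ and $b'$. So $\Sigma$ contains a path from $b$ to $b'$ on which $h\ge s$, and hence $X\cdot n>g(n)$. This path forms a crossing pair with $\a_n$, and it shows that $w(-n)>0$. This is a contradiction.

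\smallskip
{\em Step 2: the position of the pass.} Take truncations with $|X_j-X|\le\e_j\to0$, and put $\ell_j=\ell_{X_j}$. By Step 1, $|\ell_j-g|\le\e_j$ on $O$. After shrinking $O$, the height hypothesis of Lemma \ref{pass} holds throughout $O$ for all large $j$. So outside a finite set, $\ell_j$ is touched from above by the solutions given by that lemma. This has two consequences. First, $\ell_j$ is a supersolution by Lemma \ref{barrier}. Second, at almost every point $\ell_j$ is differentiable and has the same gradient as the touching solution, so that
\begin{equation}\label{position}
\nabla\ell_j+\ell_j\,n\in X(\Sigma)\qquad\text{almost everywhere in }O.
\end{equation}

Let $\chi\ge0$ be a smooth function with compact support in $O$. We test the supersolution $v=\ell_j-g$ with $\chi(\e_j-v)\ge0$. Since the $\ell_j$ are uniformly Lipschitz, this gives
\[\int\chi|\nabla v|^2\le\int(\e_j-v)\big(\nabla v\cdot\nabla\chi-2v\chi\big)\le C\e_j.\]
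Hence a subsequence of $\nabla\ell_j$ converges to $\nabla g$ almost everywhere. Since $X(\Sigma)$ is closed, \eqref{support} and \eqref{position} show that $Y(p(n))\in X(\Sigma)$ for almost every $n\in O$. By continuity, $Y(p)\in X(\Sigma)$.

The last statement of the theorem follows from Corollary \ref{vanish}.
\end{proof}

\begin{thm}\label{unique}{\bf (Uniqueness and embeddedness)}
Let $\Gamma$ be a smooth simple closed curve in $\R^3$ with $\lambda_1(\Omega(\Gamma))>2$. Then $\Gamma$ bounds exactly one minimal surface which is regular at the boundary, and this surface is a smoothly embedded disk.
\end{thm}

\begin{proof}
Let $Y:D\to\R^3$ be the minimal disk of Theorem \ref{douglas}, and let $M$ be the embedded surface of Theorem \ref{hs}. By Theorem \ref{contain}, $Y(D)\subset M$. So $\partial M$ is contractible in $M$, and $M$ is a disk.

Now let $X:\Sigma\to\R^3$ be any minimal surface bounded by $\Gamma$ which is regular at the boundary. Applying Theorem \ref{contain} to the disk $M$, we get $M\subset X(\Sigma)$. It remains to show that $X$ is a homeomorphism onto $M$.

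Let $q$ be a point of $\Gamma$ farthest from the origin. Since $|X|^2$ is subharmonic, the only preimage of $q$ is the one on $\partial\Sigma$. Hence near $q$, the set $X(\Sigma)$ is a smooth half disk, covered once, with its edge on $\Gamma$. It contains $M$ near $q$, so it coincides with $M$ there.

Let $G\subset\Sigma$ be the open set of points which have a neighborhood mapped into $M$. We have just seen that $q\in G$. We claim that a point $p\in\overline G$ belongs to $G$ if either $X(p)\in\inr M$ or $p\in\partial\Sigma$.

In the first case, $p$ is an interior point and the claim follows from analyticity. In the second case, $M$ and the image of a small half disk at $p$ share open sets arbitrarily close to $X(p)$. So they have the same tangent plane at $X(p)$, and they are minimal graphs over the same side of the projection of $\Gamma$. These graphs agree on an open set, hence near $X(p)$. This proves the claim.

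It follows that $G$ contains $\partial\Sigma$. It also follows that on $G_0=G\cap X^{-1}(\inr M)$, the map $X:G_0\to\inr M$ is proper. This map is conformal, so it is a branched covering. It has one sheet near $q$, so it is a homeomorphism. Near each point of $\partial\Sigma$, the map $X$ is a homeomorphism onto an open subset of $M$. Therefore $G_0\cup\partial\Sigma$ is open in $\Sigma$ and is mapped homeomorphically onto the compact set $M$. Since $\Sigma$ is connected, $G_0\cup\partial\Sigma=\Sigma$.
\end{proof}

\begin{rmk}
A minimal surface bounded by a smooth curve is smooth up to the boundary \cite{Hi}. So regularity at the boundary only means that there are no boundary branch points. If $\Gamma$ lies on the boundary of a convex body, this is automatic by the Hopf lemma. For all curves, Theorem \ref{contain} applies without this assumption.
\end{rmk}

\begin{rmk}\label{rado}
Suppose that $\Gamma$ is smooth and projects diffeomorphically onto a convex curve of positive curvature in the horizontal plane. Then every nearly horizontal direction is a one-bridge direction. So $\Omega(\Gamma)$ lies in two opposite caps which are smaller than hemispheres, and $\lambda_1(\Omega(\Gamma))>2$. In this case Theorem \ref{unique} is the theorem of Rad\'o and Meeks.
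\end{rmk}

\section{Applications to Curves of Small Total Curvature}\label{applications}

In this section, we replace the eigenvalue condition by a condition on the area of $\Omega(\Gamma)$. Since $\Omega(\Gamma)$ is symmetric, the relevant Faber--Krahn inequality is the one on the projective plane $\RP^2$, which has area $2\pi$. We start with the known isoperimetric inequality there (cf. \cite{HHM}). Let
\[P(s)=s(2-s)\ \text{ for }0\le s\le\tfrac12,\qquad P(s)=1-s^2\ \text{ for }\tfrac12\le s\le1.\]

\begin{lem}\label{iso}
If a region in $\RP^2$ has area $2\pi s$ and smooth boundary of length $L$, then $L^2\ge4\pi^2P(s)$.
\end{lem}

\begin{proof}
Each boundary curve is two-sided, so it bounds a disk in $\RP^2$. These disks are nested or disjoint. The outermost ones contain either the region or its complement, so their total area $A$ satisfies $2\pi\min\{s,1-s\}\le A\le2\pi$. Each disk lifts to $S^2$, where a disk of area $a$ has perimeter at least $\sqrt{a(4\pi-a)}$. This function is subadditive and increasing on $[0,2\pi]$, and the lemma follows.
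\end{proof}

The bounded $C^1$ solution of $(Py')'+2y=0$ near $s=0$, normalized by $y(0)=1$, is $y=1-s$ for $s\le\frac12$. It continues as
\[y(s)=\t\frac34\,(1-s\artanh s)-\Big(\frac12-\frac38\log3\Big)s\qquad\text{for }\tfrac12\le s<1.\]
Indeed, $s$ and $1-s\artanh s$ both solve the equation for $s\ge\frac12$, and this combination has value $\frac12$ and derivative $-1$ at $s=\frac12$. The function $y$ is decreasing and has a single zero $s_0$. Since $\artanh\frac45=\log3$, we have $y(\frac45)=0.35-0.3\log3>0$. Thus
\[s_0>\tfrac45,\]
and numerically $s_0\approx0.8078$.

\begin{thm}\label{area}
If $O=-O\subset S^2$ is open and $|O|<4\pi s_0$, then $\lambda_1(O)>2$.
\end{thm}

\begin{proof}
Let $\sigma=|O|/4\pi<s_0$. By continuity, there is $\lambda>2$ such that the solution $y_\lambda$ of $(Py')'+\lambda y=0$ which is regular at $0$, with $y_\lambda(0)=1$, is positive on $[0,\sigma]$.

Replacing a test function $f$ by $(f(n)^2+f(-n)^2)^{1/2}$ does not increase its Rayleigh quotient. So it suffices to consider smooth even functions $f\ge0$ with compact support in $O$, which we regard as functions on $\RP^2$. Let $u$ be the decreasing function on $[0,1]$ for which $\{u>\tau\}$ has length $\operatorname{Area}\{f>\tau\}/2\pi$ for all $\tau$. It vanishes on $[\sigma,1]$. By the coarea formula and Lemma \ref{iso},
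\[\int_{\RP^2}f^2=2\pi\int_0^\sigma u^2\,ds,\qquad\int_{\RP^2}|\nabla f|^2\ge2\pi\int_0^\sigma P\,(u')^2\,ds.\]
Since $P(0)=0$ and $u(\sigma)=0$, integration by parts gives
\[\int_0^\sigma\big(P\,(u')^2-\lambda u^2\big)\,ds=\int_0^\sigma P\,y_\lambda^2\,\big((u/y_\lambda)'\big)^2\,ds\ge0.\]
Hence $\lambda_1(O)\ge\lambda>2$.
\end{proof}

Combining this with Theorem \ref{unique}, we get the following.

\begin{cor}\label{fifth}{\bf (One fifth of the directions suffice)}
Let $\Gamma$ be a smooth simple closed curve in $\R^3$ whose one-bridge directions make up at least one fifth of the area of $S^2$. Then $\Gamma$ bounds exactly one minimal surface which is regular at the boundary, and this surface is an embedded disk.
\end{cor}

\begin{rmk}
Some lower bound on the proportion is necessary. By Theorem \ref{milnor}, a curve of total curvature less than $4\pi$ has a set of one-bridge directions of positive area, and some of these curves bound minimal M\"obius strips \cite{EWW}.

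On the other hand, the hypothesis puts no bound on the total curvature. Start with a smooth curve for which the proportion is more than one fifth. Replace a short arc by an arc of arbitrarily large total curvature, whose tangent directions stay close to a fixed vector $v$. This changes $\Omega(\Gamma)$ only in a thin band around the great circle $v^\perp$.
\end{rmk}

Finally, we turn to total curvature. Here no smoothness is needed.

\begin{thm}\label{tc}
Let $\Gamma$ be a simple closed curve in $\R^3$ of total curvature less than $2\pi(1+s_0)$, for example at most $3.6\pi$. Then $\Gamma$ bounds exactly one minimal surface, and this surface is an embedded disk.
\end{thm}

\begin{proof}
The function $\mu$ of Theorem \ref{milnor} is at least $1$ almost everywhere, and at least $2$ almost everywhere on $\Omega(\Gamma)$. So the total curvature is at least $2\pi+\frac12|\Omega(\Gamma)|$. It follows that $|\Omega(\Gamma)|<4\pi s_0$, and $\lambda_1(\Omega(\Gamma))>2$ by Theorem \ref{area}.

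A curve of finite total curvature is rectifiable, so $\Gamma$ bounds a minimal disk $Y:D\to\R^3$. Let $X:\Sigma\to\R^3$ be any minimal surface bounded by $\Gamma$. Both maps are injective by Theorem \ref{eww}, and $Y(D)\subset X(\Sigma)$ by Theorem \ref{contain}. Hence $X^{-1}\circ Y$ is an embedding of $D$ in $\Sigma$ which takes $\partial D$ onto $\partial\Sigma$. Its image is compact, and its interior is open and closed in $\inr\Sigma$. So it is a homeomorphism, and $X$ and $Y$ are the same minimal surface.
\end{proof}

\begin{rmk}
White \cite{Wh} defines $\kappa$ to be the infimum of the total curvatures of smooth simple closed curves which bound a minimal surface other than a disk, and proves that $\kappa>3\pi$. Theorem \ref{tc} and the M\"obius strips of \cite{EWW} give
\[3.6\pi<2\pi(1+s_0)\le\kappa<4\pi.\]
\end{rmk}

\section{Final Remarks}

For a smooth curve with $\lambda_1(\Omega(\Gamma))>2$, the area minimizing disk and the absolutely area minimizing surface coincide, and the curve bounds no other immersed minimal surface. So for these curves, none of the phenomena found in \cite{BC} can occur. There is no conflict with the density results of that paper. The constructions there change the curve by a small amount in the $C^0$ topology, and such a change can destroy all of its one-bridge directions.

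We do not expect the constant in Theorem \ref{tc} to be sharp. We used only the area of $\Omega(\Gamma)$, and not the fact that this set comes from a closed curve. It would be interesting to determine $\kappa$.

Our argument never uses orientability, so by itself it cannot reach $4\pi$. It does, however, reduce the conjecture for orientable surfaces to a question about the separation function. Let $\Gamma$ have total curvature less than $4\pi$, and suppose that it bounds a minimal surface $X$ which is different from a minimal disk $Y$. By Theorem \ref{contain} and the proof of Theorem \ref{tc}, their separation function is positive somewhere. The proof of Corollary \ref{vanish} gives $\lambda_1(\{w>0\})\le2$. So $\{w>0\}$ has area at least $2\pi$, by the Faber--Krahn inequality on $S^2$. Let
\[A=\{n: w(n)>0\text{ and }w(-n)>0\},\]
and let $\Omega_3$ be the set of directions in which $\Gamma$ has at least three local maxima. Then $|\Omega(\Gamma)|\ge4\pi-|A|$, and by Theorem \ref{milnor} the total curvature of $\Gamma$ is at least
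\[4\pi-\tfrac12\big(|A|-|\Omega_3|\big).\]
Thus the conjecture would follow from the inequality $|A|\le|\Omega_3|$ for orientable $X$. We have not been able to prove this.

Finally, the proof depends on the Gauss map and on the planes of $\R^3$. It is natural to ask whether there is a similar condition in higher codimension, or for curves in the boundary of a general mean convex $3$-manifold.

\begin{thebibliography}{EWW}

\bibitem[BdC]{BdC} J. L. Barbosa and M. do Carmo, {\em On the size of a stable minimal surface in $R^3$}, Amer. J. Math. {\bf 98} (1976), 515--528.

\bibitem[BC]{BC} T. Bourni and B. Coskunuzer, {\em Area minimizing surfaces in mean convex 3-manifolds}, J. Reine Angew. Math. {\bf 704} (2015), 135--167.

\bibitem[Do]{Do} J. Douglas, {\em Solution of the problem of Plateau}, Trans. Amer. Math. Soc. {\bf 33} (1931), 263--321.

\bibitem[EWW]{EWW} T. Ekholm, B. White and D. Wienholtz, {\em Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. {\bf 155} (2002), 209--234.

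\bibitem[FeF]{FeF} H. Federer and W. H. Fleming, {\em Normal and integral currents}, Ann. of Math. {\bf 72} (1960), 458--520.

\bibitem[HSi]{HSi} R. Hardt and L. Simon, {\em Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. {\bf 110} (1979), 439--486.

\bibitem[Hi]{Hi} S. Hildebrandt, {\em Boundary behavior of minimal surfaces}, Arch. Rational Mech. Anal. {\bf 35} (1969), 47--82.

\bibitem[HHM]{HHM} H. Howards, M. Hutchings and F. Morgan, {\em The isoperimetric problem on surfaces}, Amer. Math. Monthly {\bf 106} (1999), 430--439.

\bibitem[Me]{Me} W. H. Meeks III, {\em Uniqueness theorems for minimal surfaces}, Illinois J. Math. {\bf 25} (1981), 318--336.

\bibitem[MP]{MP} W. H. Meeks III and J. P\'erez, {\em A survey on classical minimal surface theory}, University Lecture Series 60, Amer. Math. Soc., 2012.

\bibitem[MY]{MY} W. H. Meeks III and S.-T. Yau, {\em The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. {\bf 179} (1982), 151--168.

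\bibitem[Mi]{Mi} J. Milnor, {\em On the total curvature of knots}, Ann. of Math. {\bf 52} (1950), 248--257.

\bibitem[Ni]{Ni} J. C. C. Nitsche, {\em A new uniqueness theorem for minimal surfaces}, Arch. Rational Mech. Anal. {\bf 52} (1973), 319--329.

\bibitem[Ra]{Ra} T. Rad\'o, {\em On the problem of Plateau}, Springer, Berlin, 1933.

\bibitem[Tk]{Tk} V. G. Tkachev, {\em Support functions of sections of $p$-minimal tubes}, preprint (2026), arXiv:2611.29625.

\bibitem[Wh]{Wh} B. White, {\em Boundary singularities in mean curvature flow and total curvature of minimal surface boundaries}, Comment. Math. Helv. {\bf 97} (2022), 669--689.

\end{thebibliography}

\end{document}
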